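# Finite-time blow-up for the forced 2D Euler–Boussinesq–Bénard equations with supercritical dissipation

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study the two-dimensional Euler equations coupled to a temperature that diffuses with order $\beta$. For every $0<\beta<1$ we construct a smooth finite-energy solution that starts from rest and blows up in finite time. Its external forces belong to $L^1_tW^{1,p}_x$ up to the singular time, for a subcritical exponent $p>2/\beta$. For $1\le\beta\le2$, forces of this class never cause such a blow-up. Hence the order $\beta=1$ in the theorems of Hmidi–Keraani–Rousset and Ye is the exact threshold in this class, although the maximum principle is subcritical as soon as $\beta>1/2$.

**AMS Subject Classification 2020:** 35Q35; 35B44; 35R11; 76B03.

**Keywords:** Bénard equations; Boussinesq equations; Supercritical dissipation; Finite-time blow-up.

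## 1. Introduction and main results

With a body force $f$ and a heat source $g$, the Euler–Boussinesq–Bénard system in the plane reads

$$
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla\Pi=\theta e_2+f,\\
\partial_t\theta+u\cdot\nabla\theta+\Lambda^\beta\theta=\gamma u_2+g,\\
\nabla\cdot u=0.
\end{cases}\tag{1.1}
$$

The unknowns are the velocity $u$, the pressure $\Pi$ and the temperature $\theta$. Here $\Lambda=(-\Delta)^{1/2}$ and $\gamma\in\mathbb R$. The choice $\gamma=0$ gives the Euler–Boussinesq system, and $\gamma>0$ models heating from below. We write $\omega=\operatorname{curl}u$.

The order of diffusion known to give global regularity has been lowered in several steps. For $\gamma=0$, Chae [3] treated $\beta=2$, Hmidi and Zerguine [14] treated $1<\beta<2$, and Hmidi, Keraani and Rousset [13] reached $\beta=1$. For the Bénard system the corresponding results are due to Danchin and Paicu [9], Wu and Xue [23], and Ye [25]. Hmidi [12] weakened the critical diffusion by a logarithm, and Xu and Xue [24] studied Yudovich type solutions for $\beta\le1$. For recent progress with fractional viscosity, see [18, 21]. Global regularity for large data is not known for any $\beta<1$.

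Without diffusion, singularities do form. They were obtained by Chen and Hou [4] in the presence of a boundary, by Elgindi and Pasqualotto [11] from Hölder data, and by Córdoba, Laín-Sanclemente and Martínez-Zoroa [6] with Hölder forces in both equations. A smoothly forced singularity is announced in [1]. The result closest in form to ours is that of Córdoba, Martínez-Zoroa and Zheng [8]: the 3D Navier–Stokes equations with dissipation of small order blow up with a force in $L^1_tC^{1,\epsilon}_x$.

Scaling does not single out $\beta=1$. For $\gamma=0$ the system is invariant under

$$\omega\mapsto\lambda^\beta\omega(\lambda^\beta t,\lambda x),\qquad \theta\mapsto\lambda^{2\beta-1}\theta(\lambda^\beta t,\lambda x).$$

Thus $L^{2/\beta}$ is critical for the vorticity, and the bound on $\|\theta\|_{L^\infty}$ is subcritical when $\beta>1/2$. In that range, diffusion erases a temperature contrast of width $\ell$ in time $\ell^\beta$, long before the time $\ell^{1/2}$ that buoyancy needs to overturn it. One could therefore hope to extend the global theory well below $\beta=1$. Our main result shows that, in the following Sobolev class, it cannot be extended to any smaller order. Let

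$$X^p=\{F\in L^2(\mathbb R^2):\nabla F\in L^p(\mathbb R^2)\},\qquad 2<p<\infty .$$

**Theorem 1.1.** *Let $0<\beta<1$ and $\gamma\in\mathbb R$. There exist $p>2/\beta$, $T<\infty$ and $u,\theta,f,g\in C^\infty([0,T);H^\infty(\mathbb R^2))$ satisfying (1.1), such that $u(0)=0$, $\theta(0)=0$ and*

$$f,\ g\in L^1(0,T;X^p).$$

*The velocity is supported in a fixed ball, and $u,\theta$ are bounded in $L^2\cap L^\infty$ on $[0,T)$. However,*

$$\lim_{t\to T}\|\omega(t)\|_{L^{2/\beta}}=\infty,\qquad \int_0^T\|\nabla\theta(t)\|_{L^\infty}\,dt=\infty .$$

*In particular $\|u(t)\|_{X^p}\to\infty$.*

The next statement shows that this class is subcritical and that the range of $\beta$ is optimal. It follows from known methods, mainly those of [13, 25].

**Theorem 1.2.** *Let $0<\beta\le2$ and $\max\{2,2/\beta\}<p<\infty$. Let $u,\theta\in C^\infty([0,T);H^\infty)$ solve (1.1) with $T<\infty$ and $f,g\in L^1(0,T;X^p)$.*

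*(i) The norm $\|(u,\theta)(t)\|_{X^p}$ is bounded on an initial time interval. The bound and the length of the interval depend only on $\beta,\gamma,p$ and the norms of the data and forces.*

*(ii) If $\beta\ge1$, then $\sup_{t<T}\|(u,\theta)(t)\|_{X^p}<\infty$.*

**Remark 1.1.** The forces in Theorem 1.1 are smooth before $T$, but are not claimed to be smooth at $T$. The exponent $p$ given by the proof is close to $2/\beta$. The unforced and smoothly forced problems are not settled here. For general data $X^p$ is not a uniqueness class, even for the forced Euler equations [22]. Our solution is the unique classical solution on $[0,T)$.

**Remark 1.2.** The singularity forms slowly compared with the turnover time of the flow. The proof has three parts.

1. A thin ring of alternating circular jets is a steady Euler flow of any amplitude. In an unstable temperature gradient, the buoyancy averaged over its streamlines makes it grow exponentially.
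2. The ring carries heat upward and creates a much stronger unstable gradient just above itself, where a smaller ring grows. The growth rates can be made to increase because $\beta<1$.
3. The rest of the buoyancy is too large to be put into $f$. We balance it by a weak steady stream that flows past the rings as if they were rigid cylinders. A reflection symmetry prevents vorticity from accumulating in this stream.

Building a forced singularity in successive layers, each amplifying a tiny seed of the next, is an idea of Córdoba, Martínez-Zoroa and their collaborators [6, 7, 8]. Averaging weak forces over closed Euler streamlines is classical; see Batchelor [2] and, for convection, Proctor [20]. The net force on each cylinder is balanced by the Kutta–Joukowski lift.

Section 2 contains linear estimates. Theorem 1.1 is proved in Section 3 and Theorem 1.2 in Appendix A.

## 2. Preliminaries

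We write $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{F,G\}=\nabla^\perp F\cdot\nabla G$. Polar coordinates are $(r,\phi)$, and a field $V(r)e_\phi$ is called *circular*. The *axis* is $\{x_1=0\}$. The words *even* and *odd* refer to the reflection $\widetilde F(x)=F(-x_1,x_2)$, and $F^e,F^o$ are the even and odd parts of $F$.

Our objects depend on a large parameter $R$. A function is *tame* if, for each $k$, its $C^k$ norm is at most $R^{C_k}$ for large $R$. These exponents, and the exponent in any bound $R^C$, depend only on parameters fixed earlier in the argument. In the end only finitely many derivatives are used.

**Lemma 2.1.** *Let $b$ be a smooth divergence-free field with bounded derivatives. The solution operator $\mathcal S(t,s)$ of $\partial_t+b\cdot\nabla+\Lambda^\beta$ preserves positivity, and, with $C$ independent of $b$,*

$$\|\mathcal S(t,s)\|_{L^{q}\to L^{q'}}\le C(t-s)^{-\frac2\beta(\frac1q-\frac1{q'})},\qquad 1\le q\le q'\le\infty.\tag{2.1}$$

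*Suppose $\beta<1$ and $2\le p<\infty$. A solution $\vartheta$ with source $F$ satisfies*

$$\frac d{dt}\|\nabla\vartheta\|_{L^p}^p+\|\nabla\vartheta\|_{L^p}^p\le C(1+\|\nabla b\|_{L^\infty})^C\|\vartheta\|_{L^p}^p+C\|\nabla F\|_{L^p}^p.\tag{2.2}$$

*If moreover $b$ is independent of time, $\mathcal L_b=\Lambda^\beta+b\cdot\nabla$ has a positivity-preserving inverse, and*

$$\|\mathcal L_b^{-1}F\|_{H^k}\le C_k(1+\|\nabla b\|_{C^k})^{C_k}\big(\|F\|_{L^1}+\|F\|_{H^k}\big).\tag{2.3}$$

*Proof.* Positivity and contraction in $L^q$ follow from the maximum principle [5]. The drift disappears from the $L^2$ identity. Nash's argument [19], duality and interpolation therefore give (2.1).

For (2.2), test the equation for $\partial_i\vartheta$ with $|\partial_i\vartheta|^{p-2}\partial_i\vartheta$. Since $(x-y)(|x|^{p-2}x-|y|^{p-2}y)\ge c|x-y|^p$, the dissipation controls $\|\nabla\vartheta\|^p_{\dot W^{\beta/p,p}}$. Interpolate $\|\nabla\vartheta\|_{L^p}$ between this norm and $\|\vartheta\|_{L^p}$.

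Finally, $\mathcal L_b^{-1}=\int_0^\infty\mathcal S(t,0)\,dt$ maps $L^1\cap L^2$ to $L^2$, because $1/\beta>1$. The $H^k$ energy estimate and interpolation give (2.3). ∎

We use two standard facts. If $\Lambda^\beta F=0$ in $B(x,d)$, the Poisson formula for balls [17] gives

$$|\nabla^kF(x)|\le C_kd^{\beta-k}\int\frac{|F(y)|\,dy}{(d+|x-y|)^{2+\beta}}.\tag{2.4}$$

For $A\in C_c^\infty(\{\frac12<|x|<2\})$ and $|\lambda|\ge1$, stationary phase [15, Section 7.7] gives

$$\Big\|\Lambda^{-\beta}(A|x|^{i\lambda})-|x|^{i\lambda}|\lambda|^{-\beta}\sum_{j<N}\lambda^{-j}P_jA\Big\|_{C^k(|x|\le3)}\le C_{k,N}|\lambda|^{C_k-N}\|A\|_{C^{2N+C_k}}.\tag{2.5}$$

Here $P_0=|x|^\beta$, and $P_j$ is a rotation-invariant differential operator of order at most $2j$.

The last lemma concerns the steady Euler operator $\{\psi,\Delta\psi\}$ linearized at a circular flow $Ve_\phi$:

$$\mathcal M\varphi=r^{-1}\partial_\phi(V\Delta\varphi-\omega_0'\varphi),\qquad\omega_0=V'+V/r .$$

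If $V(a)=V(b)=0$, Green's formula and $\Delta(Ve_\phi)=\omega_0'e_\phi$ give

$$\int_{a<r<b}(\mathcal M\varphi)\,x\,dx=\oint_{r=b}V'\varphi\,e_\phi\,ds-\oint_{r=a}V'\varphi\,e_\phi\,ds.\tag{2.6}$$

**Lemma 2.2.** *Let $V$ be tame on $[a,b]\subset[0,2]$, with $V(a)=V(b)=0$ and $|V|+|V'|\ge R^{-C}$. Assume either that $a\ge R^{-C}$, or that $a=0$ and $V$ is linear on $[0,R^{-C}]$. Let $\tau$ be tame with zero mean on every circle $r=\mathrm{const}$. Prescribe tame boundary values, none at $r=0$, for which the right side of (2.6) equals $\int\tau x\,dx$.*

*Then for any $q<\infty$ and $Q>0$ there is a tame $\varphi$ with these boundary values and $\|\mathcal M\varphi-\tau\|_{L^q}\le R^{-Q}$.*

*Proof.* The zeros $r_i$ of $V$ are $R^{-C}$-separated, and $|V(r)|\ge R^{-C}\min_i|r-r_i|$. At each interior zero prescribe $\varphi=\mathbf a_i\cdot e_\phi$. Its boundary integral in (2.6) is $\pi r_iV'(r_i)\mathbf a_i$. We can thus choose the vectors $\mathbf a_i$ successively so that the moment condition holds between every two consecutive zeros.

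Subtract a tame extension of all these values that vanishes near the origin. It remains to treat one interval between zeros, with zero boundary values and $\int\tau x\,dx=0$.

Let $\delta_1$ be a large negative power of $R$. Cut off $\tau$ radially within distance $\delta_1$ of the ends, and restore its moment with an interior bump. This changes $\tau$ by at most $R^C\delta_1^{1/q}$ in $L^q$. For $\varphi=V\sum_{k\ne0}\eta_k(r)e^{ik\phi}$, the equation $\mathcal M\varphi=\tau$ becomes

$$(rV^2\eta_k')'-(k^2-1)\frac{V^2}{r}\eta_k=\frac{r^2\tau_k}{ik}.\tag{2.7}$$

Solve (2.7) on the interval shortened by $\delta_2\ll\delta_1$ at both ends, with Neumann conditions. At an end next to the origin impose instead $r\eta_k'=(|k|-1)\eta_k$, and continue $\eta_k$ as a multiple of $r^{|k|-1}$. Then $\varphi$ is harmonic near the origin.

For $|k|=1$ the problem is solvable because the moment vanishes, and $\eta_k'$ is zero within $\delta_1$ of the ends. For $|k|\ge2$ the maximum principle gives $|\eta_k|\le\sup r^3|\tau_k|/V^2$. Near an end away from the origin, integration of (2.7) gives $|\eta_k'|\le R^Ck^2\|\eta_k\|_{L^\infty}$. These bounds are independent of $\delta_2$ and decay rapidly in $k$.

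At each such end, cut off $\eta_k$ on the scale $\delta_2$. There $|V|\le R^C\delta_2$, so the error in (2.7) is bounded independently of $\delta_2$. It is supported in a layer of width $O(\delta_2)$. Taking $\delta_2$ to be a sufficiently negative power of $R$ gives the estimate. Tameness follows by differentiating (2.7). ∎

## 3. The proof of Theorem 1.1

Fix $0<\beta<1$ and put

$$\nu=\frac{\beta(1-\beta)}8,\qquad\alpha=\frac{1-\beta-\nu}4 .$$

Then $0<\nu\le\alpha<1/4$. The first three subsections carry out the three parts of Remark 1.2, and the fourth assembles the solution.

### 3.1. A single ring

We work with a ring of radius one. Its half-width, frequency and amplitude are

$$w=R^{3\alpha-1},\qquad\mu=R^4,\qquad U_*=(R^{-\alpha}\mu^\beta w^{-\beta})^{1/2}.$$

A *profile* is a finite sum $U=\sum_kA_k(r)r^{ik\mu}$ with $A_k\in C_c^\infty(1-w,1+w)$, identified with its list of coefficients. It has *size* $M$ if $|\partial_r^jA_k|\le C_jMw^{-j}$. The constants and the range of $k$ are independent of $R$. It is *alternating* if it is real and only odd integers $k$ occur.

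Let $c_\beta|y|^{\beta-1}$ be the one-dimensional kernel of $\Lambda^{-\beta}$. Fix a real $\chi\in C_c^\infty(-1,1)$ with

$$c_\beta(1-\beta)\int\chi(y)^2(10-y)^{\beta-2}dy=2,$$

and put $U^\circ=U_*\chi(\frac{r-1}w)\cos(\mu\log r)$.

The circular flow with angular velocity $U$ changes an ambient temperature $h$ into $h+S_Uh$, where

$$S_Uh=-\mathcal L^{-1}(U\partial_\phi h),\qquad\mathcal L=\Lambda^\beta+U\partial_\phi .$$

We first expand the response to $h=-H(r)\sin\phi$, where $H$ is real and $|\partial_r^jH|\le C_jw^{-j}$ on the ring. Write $S_Uh=\operatorname{Re}(Ze^{i\phi})$ and define

$$IF=e^{-i\phi}\Lambda^{-\beta}(Fe^{i\phi}),\qquad F_1=UH,\qquad F_{j+1}=U\,IF_j .$$

The operator $I$ preserves real radial functions. Since $\mathcal L(e^{i\phi}IF_j)=(F_j+iF_{j+1})e^{i\phi}$, we have

$$Z=\sum_{j=1}^N(-i)^{j-1}IF_j+(-i)^Ne^{-i\phi}\mathcal L^{-1}(F_{N+1}e^{i\phi}).\tag{3.1}$$

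Call an error *negligible* if it can be made smaller than any prescribed power of $R$, in any fixed $C^k$ norm on $\{r\le3\}$, by taking the expansions long enough. Two rules describe the action of $I$.

* By (2.5) and $\mu w^2\ge R^2$, up to a negligible error $I$ acts locally on a harmonic $k\ne0$. It multiplies the coefficient by $(|k|\mu)^{-\beta}$, with a correction of relative size $w\le R^{-\alpha}$.
* If the zero harmonic has size $M$, integration of the Riesz kernel over the ring gives $|\partial_r^jIA_0|\le C_jMw^{\beta-j}$. This uses $\beta<1$.

Let $U$ be alternating of size $U_*$. Up to negligible errors, $F_j$ is then a profile whose harmonics have the parity of $j$, and

$$F_{2j+1}\text{ has size }R^{-j\alpha}U_*,\qquad F_{2j}\text{ has size }R^{-j\alpha}w^{-\beta}.\tag{3.2}$$

By (2.3), the last term of (3.1) is negligible.

Put $\varrho=|r-1|$, $B=\{r\le1+4w\}$ and $[h]=\inf_{c\in\mathbb R}\sup_B(|h-c|+w|\nabla h|)$.

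**Proposition 3.1.** *Let $U$ be alternating of size $U_*$.*

*(i) With constants depending only on $\beta$ and $k$, we have $|S_Uh|\le C[h](1+r)^{\beta-2}$ and*

$$|\nabla^kS_Uh|\le C_k[h]\,\varrho^{-k}(1+\varrho)^{\beta-2}\qquad(\varrho\ge2w).$$

*(ii) If $|\nabla^kh|\le C_kR^k$ on $B$ for all $k\ge1$, then for every $N$,*

$$|\nabla^k(S_U-S_{-U})h|\le C_{k,N}R^{-N}(1+\varrho)^{\beta-2-k}\qquad(\varrho\ge2w).$$

*(iii) If $U-EU^\circ$ has size $R^{-\alpha/2}U_*$ and $\frac12\le E\le2$, then*

$$(\partial_2S_Ux_2)(0,1+10w)=E^2R^{\beta+\nu}\big(1+O(R^{-\alpha/4})\big).$$

*Proof.* Subtracting a constant from $h$ and cutting it off to $\{\varrho<2w\}$ does not change $S_Uh$. After this change, $h+S_Uh=\mathcal L^{-1}\Lambda^\beta h$.

(i) The singular integral formula for $\Lambda^\beta$ gives

$$|\Lambda^\beta h|\le C[h]\,w(w+\varrho)^{-1-\beta}(1+r)^{-1}.$$

The operator $\mathcal L^{-1}$ preserves positivity and agrees with $\Lambda^{-\beta}$ on radial functions. The Riesz potential of the right side is at most $C[h](1+r)^{\beta-2}$, since

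$$\sup_{y_0}\int_{\mathbb R}w(w+|y|)^{-1-\beta}|y-y_0|^{\beta-1}dy\le C.$$

The derivative bounds follow from (2.4).

(ii) Let $U_\kappa=\sum A_ke^{ik\kappa}r^{ik\mu}$, so that $U_\pi=-U$. Fix $x$ with $\varrho\ge2w$. Let $K$ be the Riesz kernel centered at $x$, multiplied by a cutoff equal to one on $\{\varrho\le w\}$ and supported in $\{\varrho<3w/2\}$. Then $S_{U_\kappa}h(x)=b(\kappa)-\langle K,\Lambda^\beta h\rangle$, where

$$b(\kappa)=\big\langle\Lambda^{\beta/2}K,\ (1+\Lambda^{-\beta/2}U_\kappa\Lambda^{-\beta/2}\partial_\phi)^{-1}\Lambda^{\beta/2}h\big\rangle .$$

A dilation removes the phase shift. With $a=-\kappa/\mu$ and $D_aF(x)=F(e^ax)$,

$$b(\kappa)=e^{(2-\beta)a}\big\langle\Lambda^{\beta/2}D_aK,\ (1+\mathcal K_a\partial_\phi)^{-1}\Lambda^{\beta/2}D_ah\big\rangle,$$

$$\mathcal K_a=e^{\beta a}\Lambda^{-\beta/2}\Big(\sum_kA_k(e^ar)r^{ik\mu}\Big)\Lambda^{-\beta/2}.$$

Multiplication by an alternating profile of size $M$ maps $\dot H^{\beta/2}$ to its dual with norm at most $CM\mu^{-\beta/2}$. To see this, split both test functions at frequency $\mu$. A high-frequency factor gains $\mu^{-\beta/2}$ in $L^2$. For two low-frequency factors, one integration by parts gives $\mu^{-1}(R+\mu^{1-\beta/2})$. Local $L^2$ norms are controlled by Sobolev embedding.

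Hence $\|\partial_a^j\mathcal K_a\|_{L^2\to L^2}\le C_jR^{j+1}$. The operator $\mathcal K_a$ is self-adjoint and commutes with $\partial_\phi$, so the resolvent has norm at most one. Each derivative in $a$ therefore costs at most $R^3$, after all factors $\partial_\phi$ are moved onto $h$. As $\mu=R^4$,

$$|b^{(j)}(\kappa)|\le C_jR^{C-j}(1+\varrho)^{\beta-2}\qquad(0\le\kappa\le2\pi).$$

Since $b$ is $2\pi$-periodic, $|b(0)-b(\pi)|\le C_j\|b^{(j)}\|_{L^\infty}$ for every $j\ge1$. Derivatives in $x$ fall on $K$ and are treated in the same way.

(iii) Take $H=r$, so that $h=-x_2$. On the upper half of the axis, $S_Uh=-\operatorname{Im}Z=IF_2-IF_4+\cdots$. Away from the ring, the nonzero harmonics contribute negligibly. The zero harmonic of $F_2-F_4+\cdots$ is

$$\tfrac12E^2R^{-\alpha}w^{-\beta}\big(\chi^2+O(R^{-\alpha/2})\big).$$

Replace the ring by a straight strip within distance $w^{2/3}$ of its top, and discard the rest. For the derivative at $r=1+10w$, both operations give a relative error $O(w^{1/3})$. By the normalization of $\chi$,

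$$\partial_rI\big[\chi(\tfrac{r-1}w)^2\big](1+10w)=-2w^{\beta-1}\big(1+O(w^{1/3})\big).$$

The claim follows from $R^{-\alpha}/w=R^{\beta+\nu}$. ∎

The tangential buoyancy force, averaged over a circle, is $\frac12\operatorname{Re}Z$. The next proposition lets the ring grow under this force.

**Proposition 3.2.** *Fix $L\ge1$ and put $s_*=-(L+9)\log R$. Let $H(s,r)$ be piecewise constant in $s\in[s_*,1]$, with $|\partial_r^j(H-r)|\le C_jR^{-\alpha}w^{-j}$ on the ring. There is an alternating profile $U(s)$, Lipschitz in $s$ and depending only on $H|_{[s_*,s]}$, with $U(s_*)=0$ and*

$$\|(r\partial_sU-\mu^\beta\operatorname{Re}Z)e_\phi\|_{C^1(B)}\le R^{-L}.\tag{3.3}$$

*Moreover, $\partial_sU$ has size $U_*$, and $U-(e^s-e^{s_*})U^\circ$ has size $R^{-\alpha/2}U_*$.*

*Proof.* Let $\mathcal D$ multiply the $k$th coefficient by $|k|^{-\beta}$. By (3.1) and (3.2), up to a negligible error,

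$$\mu^\beta r^{-1}\operatorname{Re}Z=\mathcal DU+\mathcal N(U).$$

Here $\mathcal N$ is a polynomial map on alternating profiles, and $\mathcal N(0)=0$. The two rules for $I$ also apply to its multilinear terms. They show that, on profiles of size $U_*$, it reduces the size of differences by the factor $R^{-\alpha}$. Define

$$U^{(0)}=(e^s-e^{s_*})U^\circ,\qquad U^{(i+1)}=U^{(0)}+\int_{s_*}^se^{(s-s')\mathcal D}\mathcal N(U^{(i)})\,ds'.$$

Since $0\le\mathcal D\le1$, the difference $U^{(i)}-U^{(i-1)}$ has size $e^sU_*(R^{-\alpha}\log R)^i$. Also $(\partial_s-\mathcal D)U^{(0)}=e^{s_*}U^\circ$, whose $C^1$ norm is $O(R^{-L-2})$. A sufficiently high fixed iterate has all the stated properties. ∎

### 3.2. The cascade

The construction uses two large integers $J,L$ and a small $\delta>0$. We choose $J$ first, then $L$ and the other exponents of Subsection 3.4, then $\delta$, and finally a small $\ell_0$. Set

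$$R_j=\ell_j^{-\delta},\qquad\ell_{j+1}=\ell_j/R_j,\qquad w_j=\ell_jR_j^{3\alpha-1},\qquad\Theta_j=\ell_j^{4\alpha}.$$

The centers are $z_0=0$ and $z_{j+1}=z_j+(\ell_j+10w_j)e_2$. Put

$$r_j=|x-z_j|,\qquad\varrho_j=|r_j-\ell_j|,\qquad B_j=\{r_j\le\ell_j+4w_j\}.$$

These discs are disjoint, and $B_i\subset B(z_j,2\ell_j)$ for $i\ge j$.

Let $\theta_*\in C_c^\infty$ be even and equal to $-\ell_0^{-\beta-\nu}x_2$ on the unit ball. Given profiles $U_0,\dots,U_n$ with parameters $R_0,\dots,R_n$, define

$$v_j=\ell_j^{-\beta}U_j(r_j/\ell_j)(x-z_j)^\perp,\qquad v=\sum_{j\le n}v_j,\qquad\bar\theta=\mathcal L_v^{-1}\Lambda^\beta\theta_* .$$

The field $v$ is a steady Euler flow. We have $\bar\theta=\theta_*+\sum\theta_j$, where $\theta_j=-\Lambda^{-\beta}(v_j\cdot\nabla\bar\theta)$. Ring $j$ sees the ambient temperature $h_j=\bar\theta-\theta_j$. After translation and dilation, $\theta_j=S_{U_j}h_j$. We write $[\cdot]_j$ for the corresponding seminorm and define $m_j,m_j'$ by

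$$\nabla\Big(\theta_*+\sum_{i<j}\theta_i\Big)(z_j)=\frac{\Theta_j}{\ell_j}(m_j',-m_j).$$

**Proposition 3.3.** *Suppose each $U_j$ is alternating of size $U_*$. Suppose that for $j<n$ it satisfies the hypothesis of Proposition 3.1(iii) with $|E-1|\le R_j^{-\nu/4}$. Then $\frac12\le m_j\le2$ for all $j\le n$. On $B_j$, for suitable constants $c_j$,*

$$\big|\nabla^k\big(h_j+m_j\Theta_jx_2/\ell_j-c_j\big)\big|\le C_kR_j^{-\alpha}\Theta_jw_j^{-k},\tag{3.4}$$

$$|\nabla^kh_j^o|\le C_kR_j^{-L}\Theta_jw_j^{-k}.\tag{3.5}$$

*For $\varrho_j\ge2w_j$,*

$$|\nabla^k\theta_j|+R_j^L|\nabla^k\theta_j^o|\le C_k\Theta_j\varrho_j^{-k}(1+\varrho_j/\ell_j)^{\beta-2}.\tag{3.6}$$

*All constants are independent of $n$. Those in (3.4) depend only on $\beta$ and $k$.*

*Proof.* In this proof $o(1)$ refers to $\ell_0\to0$, uniformly in $n$.

*Step 1: interaction of the rings.* Let $l\in\{0,L\}$, and suppose that functions $\varphi_i$ satisfy

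$$|\nabla^k\varphi_i|\le C_k\,\xi R_i^{-l}\Theta_i\varrho_i^{-k}(1+\varrho_i/\ell_i)^{\beta-2}\qquad(\varrho_i\ge2w_i).\tag{3.7}$$

For small $\delta$, the sums below are dominated by $i=j\mp1$, and

$$\sum_{i<j}R_i^{-l}\Theta_i\frac{\ell_j^2}{w_i^2}+\sum_{i>j}R_i^{-l}\Theta_i\le C\big(R_{j-1}^{-2\alpha+l\delta}+R_j^{-4\alpha}\big)R_j^{-l}\Theta_j\le R_j^{-l-3\alpha/2}\Theta_j .$$

On $B_j$, therefore, $\sum_{i\ne j}\varphi_i$ equals the affine Taylor polynomial of $\sum_{i<j}\varphi_i$ at $z_j$ plus a remainder $\mathcal E_j$, with

$$|\nabla^k\mathcal E_j|\le C_k\,\xi R_j^{-l-3\alpha/2}\Theta_jw_j^{-k}.\tag{3.8}$$

Also, the gradient of $\sum_{i<j}\varphi_i$ changes by at most $C\xi R_j^{-l}\Theta_j/\ell_j$ between $z_j$ and $z_{j+1}$.

Put $\xi=1+\max_j[h_j]_j/\Theta_j$. By Proposition 3.1(i), the $\theta_i$ satisfy (3.7) with $l=0$. Hence $|m_j|+|m_j'|\le C\xi$, and $|\nabla^kh_j|\le C_k\xi\Theta_jw_j^{-k}$ on $B_j$ for $k\ge1$.

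*Step 2: the odd part.* Reflection reverses a circular flow, so

$$\theta_j^o=S_{U_j}h_j^o+\tfrac12(S_{U_j}-S_{-U_j})\widetilde h_j .$$

Put $\xi'=\xi+\max_jR_j^L[h_j^o]_j/\Theta_j$. By Proposition 3.1(i) and (ii), the $\theta_i^o$ satisfy (3.7) with $l=L$ and with $\xi'$ in place of $\xi$. Thus $h_j^o$ equals $m_j'\Theta_jx_1/\ell_j$ plus a remainder as in (3.8), and $|m_j'|\le C\xi'R_j^{-L}$.

On the unit ring, $S_Ux_1$ is bounded and contains only the angular modes $\pm1$. Its derivative $\partial_1$ at $(0,1+10w)$ is tangential, and so is bounded. Since

$$\Theta_{j+1}/\ell_{j+1}=R_j^{\beta+\nu}\Theta_j/\ell_j=R_j^{-\alpha}\Theta_j/w_j,\tag{3.9}$$

we obtain $|m_{j+1}'|\le C\xi'R_j^{-L}(R_j^{-\beta}+R_j^{-\alpha/2})$. Now $m_0'=0$ and $R_{j+1}^L=R_j^{L+L\delta}$. For small $\delta$ it follows that $R_j^L|m_j'|=o(1)\xi'$. Then (3.8) gives $\xi'\le\xi+o(1)\xi'$, so $\xi'\le2\xi$.

*Step 3: the vertical gradient.* Apply Proposition 3.1(iii) to the term $-m_j\Theta_jx_2/\ell_j$ of $h_j$, and Proposition 3.1(i) to the rest. By (3.8) and (3.9),

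$$|m_{j+1}-m_j|\le C\xi R_j^{-\nu/4}.$$

Since $m_0=1$ and $\sum_jR_j^{-\nu/4}=o(1)$, we get $m_j=1+o(1)\xi$. Then $\xi\le C+o(1)\xi$, so $\xi\le C$. All the assertions follow. ∎

We now let the profiles evolve, starting at $t_0=0$. Put $\sigma_j=\frac12\ell_j^{-\nu}R_j^{-4\beta}$. During *stage $n$*, the interval $[t_n,t_{n+1}]$, the rings $0,\dots,n$ are present. Those with $j\ge n-J$ evolve and the others are frozen.

Ring $j$ has a clock $s_j$, which starts at time $t_j$ from the value $s_*$ corresponding to $R_j$. Divide stage $n$ into steps of length $R_n^{-L}/\sigma_n$. On a step beginning at $t^-$, set for each evolving ring

$$\dot s_j=\sigma_jm_j(t^-),\qquad H_j(r)=-\frac1{\pi m_j(t^-)\Theta_j}\int_0^{2\pi}h_j(t^-,z_j+\ell_jre_r)\sin\phi\,d\phi,\tag{3.10}$$

and let $U_j(s_j)$ be given by Proposition 3.2. The stage ends when $s_n=0$.

The construction continues by induction on the steps. As long as Proposition 3.3 applies, (3.4) gives the hypothesis on $H_j$, and $\sigma_j/2\le\dot s_j\le2\sigma_j$. Hence

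$$t_{n+1}-t_n\asymp\sigma_n^{-1}\log R_n .\tag{3.11}$$

Because $\sigma_{j+1}/\sigma_j=R_j^{\nu-4\beta\delta}$, the clock of a ring whose own stage is over stays in $[0,R_j^{-\nu/2}]$. The hypotheses of Proposition 3.3 are thus preserved. By (3.11), $T=\lim t_n$ is finite. Both $v$ and $\bar\theta$ are locally Lipschitz on $[0,T)$ with values in every $H^k$.

For $n>J$ we use units adapted to stage $n$. Put $R=R_n$, $j_0=n-J$ and $\bar\ell=w_{j_0-1}$. For small $\delta$ we have $R^{1/2}\le R_j\le R$ when $j_0-1\le j\le n$. Measure length, time, velocity and temperature in the units

$$\bar\ell,\qquad\bar\ell^{\nu},\qquad\bar\ell^{1-\beta},\qquad\bar\ell^{4\alpha},$$

and translate so that $z_{j_0}=e_2/2$. With $\varepsilon^2=\bar\ell^{\beta-\nu}$, the operators in the vorticity and temperature equations become

$$\partial_t\omega+\varepsilon^{-2}u\cdot\nabla\omega-\partial_1\theta,\qquad\varepsilon^2\partial_t\theta+u\cdot\nabla\theta+\Lambda^\beta\theta.\tag{3.12}$$

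The frozen rings lie outside $\{|x|\le3\}$. Since $\bar\ell\le R^{J+1-1/\delta}$, the choice of $\delta$ makes $\bar\ell$ and $\varepsilon$ smaller than any previously fixed power of $R^{-1}$.

Call a tame function $\tau$ *admissible* if it is supported in $\{|x|<1\}$, is odd outside the discs $B_{j_0},\dots,B_n$, has zero mean on each circle in $B_j$ centered at $z_j$, and satisfies

$$\int\tau x_1\,dx=0,\qquad\int_{B_j}\tau x_2\,dx=0\quad(j_0\le j\le n).$$

**Proposition 3.4.** *In these units and for large $n$, the length of stage $n$ lies between $R^{-C}$ and $R^C$, and*

$$\|\nabla v\|_{C^k}+\|\partial_tv\|_{C^k}+\|\nabla\bar\theta\|_{C^k(|x|\le3)}+\|\partial_t\bar\theta\|_{H^k}\le R^{C_k}.\tag{3.13}$$

*Moreover,*

$$\partial_1\bar\theta-\partial_t\operatorname{curl}v=\tau+\tau_1+\tau_2,$$

*where $\tau$ is admissible, $\partial_t\tau$ is tame, and, for $2/\beta\le p\le4/\beta$,*

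$$\int_{t_n}^{t_{n+1}}\|\tau_1\|_{L^p}dt\le R^{C_0-J\nu/2},\qquad\|\tau_2\|_{L^p}\le R^{C-L/2}.$$

*Here $C_0$ depends only on $\beta$. The other exponents depend only on $\beta$, $J$ and $k$.*

*Proof.* By (3.11), the length of the stage lies between $R^{-(J+1)\nu}$ and $R^{5-J\nu/2}$. The bounds on $v$ follow from Proposition 3.2. For $\nabla\bar\theta$, use (3.6) when $j<j_0$, and use (2.3) and (3.4) when $j\ge j_0$. For the time derivative, apply (2.3) to $\mathcal L_v\partial_t\bar\theta=-\partial_tv\cdot\nabla\bar\theta$.

Let $\zeta$ be a radial cutoff about $z_{j_0}$, equal to one for $r_{j_0}\le3\ell_{j_0}$ and zero for $r_{j_0}\ge4\ell_{j_0}$. For $j_0\le j\le n$ let $\zeta_j$ be radial about $z_j$, equal to one for $\varrho_j\le2w_j$ and zero for $\varrho_j\ge3w_j$. Define

$$\vartheta=\zeta(\bar\theta^e-\bar c)+\sum_j\zeta_j\bar\theta^o,\qquad\tau=\partial_1\vartheta-\sum_j\langle\partial_1(\zeta_j\bar\theta^o)\rangle_j .$$

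Here $\langle\cdot\rangle_j$ is the circular mean about $z_j$, and $\bar c$ is chosen so that $\int\vartheta=0$. Then $\tau$ is admissible. Indeed, $\int\tau x_1=-\int\vartheta=0$, and the moment on $B_j$ vanishes because $\vartheta$ is even on $\partial B_j$.

Put $\tau_1=\partial_1((1-\zeta)(\bar\theta-\bar c))$. For $j<j_0$, (2.3) and (3.4) give

$$\|\nabla\theta_j\|_{L^p}\le R^{C(\beta)}\ell_j^{2/p-\beta-\nu},$$

where $\ell_j\ge1$ is measured in the present units. These bounds are summable. For $j\ge j_0$, Proposition 3.1(i) bounds $\theta_j$ everywhere and $\nabla\theta_j$ on the support of $1-\zeta$. The contribution of $\theta_*$ is at most one for large $n$. Thus $\|\tau_1\|_{L^p}\le R^{C(\beta)}$, which gives the first estimate.

By (3.6), $(\zeta-\sum\zeta_j)\bar\theta^o$ is $O(R^{C-L/2})$ in $C^1$. For the frozen rings we use here that $\theta_j^o$ vanishes on the axis and that the bounds on $\nabla\theta_j^o$ increase geometrically with $j$.

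It remains to compare $\partial_t\operatorname{curl}v_j$ with

$$\langle\partial_1\bar\theta\rangle_j=\operatorname{curl}\big(\langle\bar\theta\cos\phi\rangle_j\,e_\phi\big)\qquad\text{on }B_j.$$

Only the first angular mode of $h_j$ enters this mean. Its cosine part is $O(R^{C-L/2})$ by (3.5). By (3.13), its sine part differs from its value at $t^-$ by $O(R^{C-L})$. By (2.3), applying $S_{U_j}$ to these errors costs only a fixed power of $R$. The remaining mean force is $\frac12m_j(t^-)\Theta_j\operatorname{Re}Z\,e_\phi$. By (3.3) and (3.10), it equals $\partial_tv_j+O(R^{C-L})$ in $C^1$. ∎

### 3.3. Absorption of the remaining buoyancy

We keep the units of stage $n$, but number its evolving discs from $0$ to $J$. Their radii $b_j$ and the gaps $d_j$ defined by $z_{j+1}=z_j+(b_j+d_j)e_2$ satisfy

$$z_0=\tfrac12e_2,\qquad b_J\ge R^{-J-1},\qquad\max\{b_0,\ b_{j+1}/d_j,\ d_j/b_j\}\le R^{-\alpha/4}.$$

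A *ring field* is a sum of circular fields $V_j(r_j)e_\phi$, with $V_j$ supported in $[b_j/2,\,b_j-R^{-J-2}]$. The evolving part of $v$ is a ring field.

Fix a smooth $\mathsf W$ on $[0,1]$, positive on $(0,1)$, with $\mathsf W(r)=r$ for $r\le\frac12$, $\mathsf W(1)=0$ and $\mathsf W'(1)=-1$. Define the Lipschitz field

$$W=\begin{cases}b_j\mathsf W(r_j/b_j)\,e_\phi&\text{in }B_j,\\(r-1)(2-r)\,e_\phi&\text{for }1<r<2,\\0&\text{elsewhere.}\end{cases}$$

**Proposition 3.5.** *Let $q=4/\beta$ and $Q>0$. Let $\tau$ be admissible and $v$ a tame ring field. Let $R^{-Q}\le\lambda\le1$, and assume that $V_j^\lambda=V_j+\lambda b_j\mathsf W(\cdot/b_j)$ satisfies*

$$|V_j^\lambda|+|(V_j^\lambda)'|\ge R^{-Q}\quad\text{on }[0,b_j],\qquad0\le j\le J.\tag{3.14}$$

*There is $Q'$, depending only on $\beta,J,Q$ and the tameness exponents, with the following property. For $0<\varepsilon\le R^{-Q'}$ there is a divergence-free $v'\in C_c^\infty(\{|x|<3\})$ such that*

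$$\|v'\|_{W^{1,\infty}}\le C\lambda,\qquad\|v'-\lambda W\|_{W^{1,q}}\le R^{Q'}\varepsilon^{1/q},$$

*and, for every ring field $\hat v$ with $\|\hat v-v\|_{C^2}\le R^{-Q'}$,*

$$\big\|\varepsilon^{-2}(\hat v+v')\cdot\nabla\operatorname{curl}(\hat v+v')-\tau\big\|_{L^q}\le R^{-Q}.$$

*Proof.* Let $D=\{|x|<1\}\setminus\bigcup B_j$, and put

$$\Phi_j(\Psi)=\frac12\oint_{\partial B_j}|\nabla\Psi|^2\sin\phi\,ds .$$

Let $\Phi_*$ be the same integral over the unit circle. In this proof $o(1)$ refers to $R\to\infty$.

*Step 1: a stream exerting no net force on the discs.* For $c\in\mathbb R^{J+1}$ with $|c|\le1$, set $a_0=\frac14$, $a_{j+1}=2a_j+c_j$, and

$$\Psi_c^0=\frac{|x|^2}4+\sum_j\Big(c_jb_j\log r_j-a_jb_j^2\frac{(x-z_j)_2}{r_j^2}\Big).$$

We claim that adding a harmonic function with gradient $o(1)$ makes $\Psi_c^0$ constant on each component of $\partial D$.

On a circle of radius $b$, measure a trace $F$, modulo constants, by $\|F\|=b^{-1}\sum|k||\widehat F_k|$. The decaying harmonic extension of a trace on $\partial B_i$ has gradient at most $C\|F\|b_i^2/r_i^2$. The interior extension of a trace on the unit circle has gradient at most $C\|F\|$. Conversely, if $h$ is harmonic for $r_j\le b_j+d$, with $d\le b_j$, Cauchy's estimates give

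$$\|h|_{\partial B_j}\|\le\frac Cd\oint_{r_j=b_j+d}|\nabla h|\,ds.\tag{3.15}$$

Take $d=d_j/2$ in (3.15). Extension from a smaller circle followed by restriction to $\partial B_j$ then has norm $o(1)$. The trace of $b_i\log r_i$ for $i>j$ has norm $O(b_id_j^{-1}\log R)=o(1)$. The same conclusions hold on the unit circle. Taking $d=b_j$, we see that extension from a larger circle has bounded trace on $\partial B_j$. The system for the correcting traces is therefore the identity, plus a bounded strictly triangular operator, plus $o(1)$. It has a bounded inverse.

Near $B_j$, the function $|x|^2/4$ and the terms with $i<j$ have total gradient $a_je_2+o(1)$. The $j$th dipole cancels this linear part on $\partial B_j$. So all traces of $\Psi_c^0$ have norm $o(1)$, and the claim follows.

Call the corrected function $\Psi_c$. It is even, affine in $c$, and tame by Schauder estimates. It satisfies $\Delta\Psi_c=1$. On $\partial B_j$ we have $\partial_r\Psi_c=2a_j\sin\phi+c_j+o(1)$, so

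$$\Phi_j(\Psi_c)/b_j=2\pi a_jc_j+o(1).$$

Both sides are quadratic polynomials in $c$. The limiting map vanishes at $c=0$ and has invertible differential there. Hence there is $c^*=o(1)$ at which all $\Phi_j$ vanish, and the differential at $c^*$ has a bounded inverse. Put $\Psi^*=\Psi_{c^*}$.

We next locate the critical points of $\Psi^*$. Along any sequence of points with $R\to\infty$, pass to a subsequence and take the largest $j$ for which $r_j/b_j$ stays bounded. In complex notation,

$$|\nabla\Psi^*|=a_j\big|1-b_j^2/(x-z_j)^2\big|+o(1).$$

If there is no such $j$, then $\nabla\Psi^*=x/2+o(1)$. The gradient is thus small only near the origin and near the points $z_j\pm b_je_1$.

Near these points, Schauder estimates give $C^2$ convergence on the relevant scale, and the limiting Hessians are nondegenerate. Each neighborhood therefore contains exactly one critical point. The one near the origin lies on the axis by symmetry. The others lie on $\partial B_j$, since $\partial_r\Psi^*$ changes sign there. If $\mathcal Z$ is this finite set, then

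$$|\nabla\Psi^*(x)|\ge C^{-1}\operatorname{dist}(x,\mathcal Z).\tag{3.16}$$

Every closed regular streamline in $D$ meets the axis. Otherwise it would enclose none of the discs, and so would enclose a critical point off the axis.

*Step 2: the equation in $D$.* Let $\delta_1$ be a large negative power of $R$. Let $\zeta$ vanish within $\delta_1$ of the critical and boundary values of $\Psi^*$, and equal one beyond distance $2\delta_1$. Put $\tau^\flat=\zeta(\Psi^*)\tau$.

The set where $\zeta(\Psi^*)\ne1$ has area at most $R^C\delta_1^{1/2}$. To see this, use (3.16) where $|\nabla\Psi^*|\le\delta_1^{1/4}$. Cover the rest by squares of side $R^{-C}\delta_1^{1/4}$, on each of which one partial derivative is at least $\delta_1^{1/4}/4$ in modulus. Thus $\|\tau^\flat-\tau\|_{L^q(D)}\le R^{-Q-2}$ for a suitable $\delta_1$.

Each remaining streamline is closed and meets the axis, so it is symmetric. Since $\tau^\flat$ is odd, its integral over one period $P$ of the flow $X_t$ of $\nabla^\perp\Psi^*$ vanishes. Therefore

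$$\Omega(x)=\frac1P\int_0^Pt\,\tau^\flat(X_t(x))\,dt$$

solves $\{\Psi^*,\Omega\}=\tau^\flat$. It is the unique solution with zero mean on each orbit, so it is even.

It is also tame. Indeed, the speed is at least $C^{-1}\delta_1$, and the level set is a single graph in each ball of radius $R^{-C}\delta_1$. This bounds $P$ by a power of $R$. The differential $DX_t$ carries $\nabla^\perp\Psi^*$ to itself. It carries $\nabla\Psi^*/|\nabla\Psi^*|^2$ to itself plus a multiple of $\nabla^\perp\Psi^*$, with coefficient at most $R^Ct$. The variational equations now bound all derivatives of $X_t$, and the implicit function theorem bounds those of $P$.

Let $\Delta\Psi^1=\Omega$ in $D$, with $\Psi^1=0$ on $\partial D$. For a large power $M$ of $R$, put $\Psi=M\Psi_c+M^{-1}\Psi^1$. By the inverse function theorem we can choose $c=c^*+O(R^CM^{-2})$, with $C$ independent of $M$, so that

$$\Phi_j(\Psi)=\int_{B_j}\tau x_1\,dx\qquad(0\le j\le J).\tag{3.17}$$

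Then $\{\Psi,\Delta\Psi\}=\tau^\flat+O(R^CM^{-2})$. Fix $M$ so that

$$\|\{\Psi,\Delta\Psi\}-\tau\|_{L^q(D)}\le2R^{-Q-2}.$$

Integration by parts gives $\int_D\{\Psi,\Delta\Psi\}x_1\,dx=\Phi_*-\sum\Phi_j$. Together with (3.17) and $\int\tau x_1=0$, this yields $|\Phi_*(\Psi)|\le CR^{-Q-2}$.

*Step 3: the discs and the outer annulus.* On each component of $\partial D$, let $Y(\phi)=\partial_r\Psi$. Let $V$ be the adjacent circular profile of $v+\lambda W$. Prescribe on that circle

$$\varphi=-\frac{Y^2}{2V'}.\tag{3.18}$$

For $B_j$, the right side of (2.6) is then $(\Phi_j,0)$, because $Y^2$ is even. By (3.17) and admissibility, Lemma 2.2 applies. It gives a tame $\varphi$ with $\|\mathcal M\varphi-\tau\|_{L^q(B_j)}\le R^{-Q-2}$.

On $1<r<2$, prescribe also $\varphi=0$ at $r=2$. The required moment is $(-\Phi_*,0)$. Apply Lemma 2.2 with source equal to $\Phi_*\cos\phi$ times a fixed radial bump. This gives $\|\mathcal M\varphi\|_{L^q}\le CR^{-Q-2}$ there, and we may take $\varphi=0$ near $r=2$.

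*Step 4: matching.* In this step $O(\varepsilon^k)$ means $\varepsilon^k$ times a tame function, with exponents independent of $\varepsilon$. Near a boundary circle of radius $b$, normalize $\Psi$ to vanish on the circle. Let $\psi_0'=V$ and $\psi_0(b)=0$. Extend $\psi_0$, $\varphi$ and $\Psi$ tamely across the circle, keeping $\psi_0$ radial.

On the curve $r=b+\varepsilon Y(\phi)/V'(b)$, Taylor's formula and (3.18) give

$$\psi_0+\varepsilon^2\varphi=O(\varepsilon^3),\qquad\partial_r(\psi_0+\varepsilon^2\varphi)=\varepsilon Y+O(\varepsilon^2),$$

$$\varepsilon\Psi=O(\varepsilon^2),\qquad\partial_r(\varepsilon\Psi)=\varepsilon Y+O(\varepsilon^2).$$

Using cutoffs near the circle, change the first function by $O(\varepsilon^3)$ so that it vanishes on the curve. Change the second by $O(\varepsilon^2)$ so that it vanishes there and has the same radial derivative as the first. Use the first function on the side of the circular flow and the second on the side of $D$.

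The resulting velocity $u$ is Lipschitz, divergence-free and compactly supported. Its vorticity jumps only across streamlines, so $u\cdot\nabla\operatorname{curl}u$ has no singular part. It equals $\varepsilon^2\mathcal M\varphi+O(\varepsilon^3)$ on one side and $\varepsilon^2\{\Psi,\Delta\Psi\}+O(\varepsilon^3)$ on the other. The regions between the circles and the curves have area $O(\varepsilon)$. For $\varepsilon\le R^{-Q'}$ with $Q'$ large, we conclude that

$$\|\varepsilon^{-2}u\cdot\nabla\operatorname{curl}u-\tau\|_{L^q}\le R^{-Q-1}.$$

The field $u-v$ also satisfies the two bounds required of $v'$.

Let $v'$ be a mollification of $u-v$ on a sufficiently small scale. By the commutator lemma of DiPerna and Lions [10, Lemma II.1], the nonlinear term converges in $L^q$ as this scale tends to zero. Finally, on the supports of ring fields, $v'-\lambda W=O(\varepsilon^2)$ in $C^2$. Concentric circular fields do not interact. Replacing $v$ by $\hat v$ therefore changes the normalized residual by at most $R^C\|\hat v-v\|_{C^2}$. Increasing $Q'$ completes the proof. ∎

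### 3.4. Completion of the proof

Define $p$ by $2/p=\beta-\delta$, with $\delta\le\beta/2$, so that $2/\beta<p\le q$. Choose $J$ with $C_0-J\nu/2\le-3$. Then choose $N=N(\beta,J)$ so that $R^N$ bounds the length of a stage and $\|\tau\|_{L^p}$, in the units of that stage. Choose $L$ so that $\|\tau_2\|_{L^p}\le R^{-N-3}$.

On finitely many initial stages take $(u,\theta)=(v,\bar\theta)$. On each later stage take

$$u=v+v',\qquad\theta=\bar\theta+\theta',$$

where, in the units of the stage,

$$\varepsilon^2\partial_t\theta'+u\cdot\nabla\theta'+\Lambda^\beta\theta'=-v'\cdot\nabla\bar\theta-\varepsilon^2\partial_t\bar\theta,\qquad\theta'(t_n)=0.\tag{3.19}$$

The field $v'$ will be piecewise constant in time and supported in $\{|x|<3\}$, with $\|v'\|_{W^{1,\infty}}\le C\lambda$. It will vanish on the last fraction $R^{-2N-4}$ of the stage. For now we allow jumps in time and count them as forces.

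*The temperature correction.* Apply (2.1) in the time variable $t/\varepsilon^2$. The decay exponents satisfy

$$\frac2\beta\Big(1-\frac1p\Big)\ge2-\beta,\qquad\frac2\beta\Big(\frac12-\frac1p\Big)\ge1-\beta .$$

The first source in (3.19) is at most $R^C\lambda$ in $L^1\cap W^{1,p}$. Its contribution to $\|\theta'\|_{L^p}$ is at most $R^C\lambda$. In the second half of the final interval, this source has been off for a time at least $R^{-C}\varepsilon^{-2}$. Its contribution is then at most $R^C\varepsilon^{2(1-\beta)}$.

By (3.13) and the $L^2$–$L^p$ estimate, the second source contributes at most

$$R^C\varepsilon^2\int_0^{R^C\varepsilon^{-2}}\min\{1,s^{-(1-\beta)/2}\}\,ds\le R^C\varepsilon^{1-\beta}.$$

Now (2.2) gives

$$\sup_t\|\nabla\theta'\|_{L^p}\le R^C(\lambda+\varepsilon^{1-\beta}),\qquad\|\nabla\theta'(t_{n+1}^-)\|_{L^p}\le R^C\varepsilon^{1-\beta}.\tag{3.20}$$

Likewise $\|\theta'\|_{L^2}\le R^C$. These exponents depend only on $\beta$ and $J$. Choose a negative power $\lambda_0\le R^{-3}$ of $R$ so that the first bound is at most $R^{-N-3}$ for $\lambda\le2\lambda_0$ and small $\varepsilon$.

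*The velocity correction.* We must arrange (3.14) at most times. The functions $F_j=V_j/(b_j\mathsf W(\cdot/b_j))$ are tame, with exponents depending only on $\beta$ and $J$. Split $[0,b_j]$ into intervals of length $\eta$. If $|F_j'|\le\eta$ at a point of one of them, then $F_j$ oscillates by at most $R^C\eta^2$ on it. At any fixed time, the set

$$\Big\{\lambda:\ \min_{j,r}\big(|F_j+\lambda|+|F_j'|\big)\le\eta^2\Big\}$$

therefore has measure at most $R^C\eta$. Choose a negative power $\eta$ of $R$ with $R^C\eta\le\lambda_0R^{-2N-4}$. Outside this set, (3.14) holds with a fixed $Q$. We take $Q\ge N+3$ and $R^{-Q}\le\lambda_0$. Let $Q'$ be given by Proposition 3.5.

Divide the stage into equal intervals on which $v$ varies by at most $R^{-Q'}$ in $C^2$ and $\tau$ varies by at most $R^{-Q}$ in $L^q$. Their number is at most a fixed power of $R$. By averaging over $\lambda\in[\lambda_0,2\lambda_0]$, we find one $\lambda$ for which (3.14) fails at no more than a fraction $R^{-2N-4}$ of the left endpoints.

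Where (3.14) holds, take $v'$ from Proposition 3.5. On the other intervals, take a very fine radial mollification of $\lambda W$, so that $u$ is a steady Euler flow at each time. On the final part of the stage, take $v'=0$.

All exponents are now fixed. Choose $\delta$ so small that $\varepsilon\le R^{-Q'}$, and that the positive powers of $\varepsilon$ and $\bar\ell$ in this subsection dominate the accompanying powers of $R$. Then choose $\ell_0$.

*The forces.* The residual in the vorticity equation (3.12) is

$$\partial_t\operatorname{curl}v'+\big(\varepsilon^{-2}u\cdot\nabla\omega-\tau\big)-\tau_1-\tau_2-\partial_1\theta' .$$

The jumps of $v'$ have total $W^{1,p}$ norm at most $C\lambda+R^C\varepsilon^{1/q}$, because all its nonzero values are close to the same field $\lambda W$. The second term is $O(R^{-Q})$ in $L^p$, except on a fraction $O(R^{-2N-4})$ of the stage, where it equals $-\tau$. The other terms are controlled by Proposition 3.4 and (3.20). The residual thus has total mass $O(R^{-3})$ as an $L^p$-valued measure in time.

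Returning to the original units multiplies this mass by $\bar\ell^{2/p-\beta}=\bar\ell^{-\delta}\le R$. Stage $n$ therefore contributes $O(R_n^{-2})$, which is summable.

Let $f$ be the Leray projection of $\partial_tu+u\cdot\nabla u-\theta e_2$. By the Calderón–Zygmund inequality, $\nabla f$ has finite mass in $L^p$. For the $L^2$ norm, the variation of $u$ during a stage is at most $R^C\bar\ell^{2-\beta}$. Moreover $\|u\cdot\nabla u\|_{L^2}\le\sum_jR_j^C\ell_j^{2-2\beta}$, and $\theta$ is bounded in $L^2$. Hence $f$ has finite mass in $X^p$.

The heat source is $g=\Lambda^\beta\theta_*-\gamma u_2$, together with the jumps that reset $\theta'$ to zero at the ends of the stages. During stage $n$ we have $\|u\|_{X^p}\le R_n^C$, and the stage lasts at most $\ell_n^\nu R_n^5$. So $u\in L^1(0,T;X^p)$. The definition of $\nu$ gives $\varepsilon^{1-\beta}\le\bar\ell^{3\nu}$. By (3.20), the jump of $\theta$ has $X^p$ norm at most

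$$R^C\big(\bar\ell^{\,2/p-\beta-\nu}\varepsilon^{1-\beta}+\bar\ell^{\,1+4\alpha}\big)\le R^C\bar\ell^{\,2\nu}\le R_n^{-2}.$$

Thus $g$ also has finite mass in $X^p$.

*Smoothing in time.* Extend $(u,\theta)$ by zero to $-1\le t<0$, which adds one jump. On compact subintervals of $[-1,T)$, the pair is bounded and has bounded variation in every $H^k$. Take a locally finite partition of unity in time and mollify each piece on a sufficiently small scale.

Convolution does not increase the mass of the forces. The errors from the partition and from the nonlinear terms tend to zero locally in $L^1_tX^p$, so their total can be made less than one. After a translation in time, we have a smooth solution of (1.1) with zero initial data and $f,g\in L^1(0,T;X^p)$. The velocity is bounded and supported in a fixed ball. The temperature is bounded by the maximum principle.

*Blow-up.* The $L^{2/\beta}$ norm of the vorticity is scale invariant. After stage $n$, Proposition 3.2 gives, with the parameters of ring $n$,

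$$\|\operatorname{curl}v_n\|_{L^{2/\beta}}\ge C^{-1}\mu U_*w^{\beta/2}\ge R_n^3 .$$

The rings are disjoint and $\|\operatorname{curl}v'\|_{L^{2/\beta}}\le C$. Since $v$ is continuous in time, a sufficiently fine smoothing preserves this lower bound up to a constant factor. Hence $\|\omega(t)\|_{L^{2/\beta}}\to\infty$, and by compact support $\|\omega(t)\|_{L^p}\to\infty$. Compact support also gives

$$\frac d{dt}\|\omega\|_{L^p}\le C\|\nabla\theta\|_{L^\infty}+\|\operatorname{curl}f\|_{L^p}.$$

Therefore $\int_0^T\|\nabla\theta\|_{L^\infty}dt=\infty$. This proves Theorem 1.1. ∎

## Appendix A. The proof of Theorem 1.2

The energy estimate bounds $u$ and $\theta$ in $L^2$. The vorticity equation gives

$$\frac d{dt}\|\omega\|_{L^p}\le\|\nabla\theta\|_{L^p}+C\|\nabla f\|_{L^p}.\tag{A.1}$$

In the $L^p$ estimate for $\partial_i\theta$, the dissipation controls $\|F_i\|_{\dot H^{\beta/2}}^2$, where $F_i=|\partial_i\theta|^{p/2}$; see [16, Lemma 3.3]. The stretching term is at most

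$$C\|\omega\|_{L^p}\sum_i\|F_i\|_{L^{2p/(p-1)}}^2\le C\|\omega\|_{L^p}\sum_i\|F_i\|_{L^2}^{2-\frac4{\beta p}}\|F_i\|_{\dot H^{\beta/2}}^{\frac4{\beta p}} .$$

Since $\beta p>2$, Young's inequality gives

$$\frac d{dt}\|\nabla\theta\|_{L^p}\le C\|\omega\|_{L^p}^{\frac{\beta p}{\beta p-2}}\|\nabla\theta\|_{L^p}+C\|\omega\|_{L^p}+C\|\nabla g\|_{L^p}.\tag{A.2}$$

Part (i) follows from (A.1) and (A.2).

Now let $\beta\ge1$ and $Y(t)=e+\sup_{s\le t}\|\omega(s)\|_{L^p}$. Then $\|u\|_{L^\infty}\le CY$. Duhamel's formula and (2.1) give $\|\theta\|_{L^p}\le C$ and

$$\|\theta(t)\|_{L^\infty}\le C+C\int_0^t\min\{Y(t),s^{-1/\beta}\}\,ds\le C\log Y(t).$$

For $\beta=1$ let $\mathcal R=\partial_1\Lambda^{-1}$. For $\beta>1$ let $\mathcal R$ be $\partial_1\Lambda^{-\beta}$ with the low frequencies smoothly removed. In both cases $\mathcal R$ is bounded on $L^p$, and

$$\|[\mathcal R,u\cdot\nabla]\theta\|_{L^p}\le C\|\nabla u\|_{L^p}\|\theta\|_{L^\infty}.$$

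For $\beta=1$ this is [25, Lemma 2.2]. For $\beta>1$ it holds because the kernel $K$ of $\mathcal R$ satisfies $|x||\nabla K|\in L^1$.

The quantity $\Gamma=\omega+\mathcal R\theta$ of Hmidi, Keraani and Rousset satisfies

$$(\partial_t+u\cdot\nabla)\Gamma=-[\mathcal R,u\cdot\nabla]\theta+(\partial_1-\mathcal R\Lambda^\beta)\theta+\mathcal R(\gamma u_2+g)+\operatorname{curl}f .$$

The second term on the right is zero or has bounded frequency support, so it is bounded in $L^p$. Hence

$$Y(t)\le C+C\int_0^tY\log Y\,ds,$$

and $Y$ is bounded on $[0,T)$. Then (A.2) bounds $\|\nabla\theta\|_{L^p}$, which proves (ii). ∎
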